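\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Quenched complexity of the Sherrington--Kirkpatrick spin glass
at the ground-state edge: proof of the $2/3$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Replica computations predict that the quenched complexity of the
Sherrington--Kirkpatrick model at zero temperature vanishes at the Parisi
ground-state energy $e_0$, and scaling arguments give the exponent $2/3$. We
prove both statements. At every energy $e$ slightly above $e_0$, the complexity
of the one-spin-flip stable states lies between two constant multiples of
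$(e-e_0)^{2/3}$. The same law holds for states that are far more stable: up to
logarithms, they have a gap $(e-e_0)^{1/3}$ in their local fields and are
enclosed by barriers of height at least $N(e-e_0)$. No Ansatz is made on the
organization of the counted states.
\end{abstract}
\maketitle

A rugged landscape is described, to a first approximation, by the number of its
minima at each depth. The logarithm of this number per degree of freedom is the
complexity. For the Sherrington--Kirkpatrick (SK) model~\cite{SK} the average
number of metastable states has been known since 1980~\cite{TE,BM80}. At zero
temperature it ceases to describe a typical sample below the energy
$e^*\simeq-0.672$~\cite{BM81,MLC}. It even remains exponentially large below
the ground-state energy $e_0\simeq-0.76317$. The bottom of the landscape
therefore requires a quenched count.

De Chirico and Leuzzi carried out this count with one step of replica symmetry
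breaking (RSB)~\cite{dCL1}. At $T=0$ their curve ends at $-0.76520$, with
finite slope. They conjectured that the exact complexity vanishes at
equilibrium, and that no range of energies above equilibrium is empty. They
have since solved the full RSB equations, which support the conjecture, and
obtained $\Sigma\sim(e-e_0)^{2/3}$ at $T=0$ by scaling
arguments~\cite{dCL2}. Both works rest on the replica method.

Rigorous results are much more limited. The annealed count has been
established~\cite{ABDLO,MW}. The second moment method shows that gapped states,
whose local fields stay away from zero, exist~\cite{DGZ,MSS}, but it does not
reach energies close to $e_0$. Exponentially many distant configurations are
known to exist at such energies~\cite{CHL}. They need not be stable, however,
and could all relax to a few minima. As far as we know, the literature contains
no proof that the complexity is even positive near $e_0$.

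In this Letter we obtain three results.
(i) We prove the zero-temperature conjecture of Ref.~\cite{dCL1} in a
neighborhood of $e_0$, together with the exponent predicted in Ref.~\cite{dCL2}.
The bounds hold in every energy window and for all but an exponentially small
fraction of the samples.
(ii) We show that the same law holds for gapped states enclosed by extensive
barriers. These differ from the dominant states of the replica solution, which
have a finite density of vanishing fields~\cite{dCL2}.
(iii) As a consequence, the lower bound carries over to exact solutions of the
Thouless--Anderson--Palmer (TAP) equations~\cite{TAP} at low temperature.
The proofs use known theorems on the equilibrium Parisi solution, notably
Lopatto's recent proof of full RSB~\cite{Lopatto}. They are stated in
Appendix~\ref{app:parisi}.

{\em Model and counting.---}We take $\cH(s)=-\sum_{i<j}J_{ij}s_is_j$ with
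$s\in\{\pm1\}^N$. The matrix $J$ is symmetric with zero diagonal, and its
entries above the diagonal are independent centered Gaussians of variance $1/N$.
Put
\begin{equation}
K_{ij}=J_{ij}s_is_j,\qquad h_i=\sum_jK_{ij},\qquad
e(s)=\frac{\cH(s)}N=-\frac1{2N}\sum_ih_i ,
\end{equation}
and $e_0=\lim_N\E\min_se(s)$, where $\E$ is the disorder average. Flipping
spin $i$ costs $2h_i$, so $s$ is a stable state if all $h_i>0$. Let
$\mathcal N(e,\delta)$ be the number of stable states with
$|e(s)-e|\le\delta$. The lower and upper quenched complexities $\Sigma_-(e)$
and $\Sigma_+(e)$ are the $\delta\to0$ limits of the $\liminf_N$ and
$\limsup_N$ of $N^{-1}\E\ln\max\{1,\mathcal N(e,\delta)\}$.

All parameters are fixed as $N\to\infty$. An event holds {\em typically} if it
fails with probability exponentially small in $N$, at a rate that may depend on
the parameters. The letters $c,C$ denote positive absolute constants, and
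$S(p)=-p\ln p-(1-p)\ln(1-p)$.

{\em Ensembles with a wall.---}We relax stability to a wall of position
$\kappa\ge0$ and steepness $\lambda\ge0$, by using the weights
\begin{equation}
W(s)=\exp\{-\lambda Nv(s)+\Psi(h_1,\dots,h_N)\},\qquad
v(s)=\frac1N\sum_i(\kappa-h_i)_+ ,
\label{eq:W}
\end{equation}
where $\Psi$ has bounded derivatives. The force on $h_i$ is
$p_i=\partial\ln W/\partial h_i$, and the wall contributes
$w_i=\lambda\one\{h_i<\kappa\}$ to it. Let $\av{\cdot}$ average over
independent samples $s,s'$ drawn with probability $W/\sum W$, and let
$\tau_{ij}=s_is_js'_is'_j$. We write $[\,\cdot\,]$ for $\E\av{\cdot}$ averaged
over the pairs $i\ne j$.

For a test function $a_{ij}$ of the fields, Gaussian integration by parts in
$J_{ij}$ gives the exact identity
\begin{equation}
[NK_{ij}a_{ij}]-[\nabla a_{ij}]
=\big[(p_i+p_j)(a_{ij}-\tau_{ij}a'_{ij})\big],
\qquad \nabla=\partial_{h_i}+\partial_{h_j},
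\label{eq:ibp}
\end{equation}
where $a'_{ij}$ is evaluated at $s'$. A term $-y\cH$ in $\Psi$ contributes
$y[a_{ij}(1-\tau_{ij})]$ to the right side, by the symmetry between $s$ and
$s'$. This contribution is nonnegative when $y,a_{ij}\ge0$.

The fraction of spins within a distance $r$ of the wall is measured by
\begin{equation}
G_r(s)=\frac1N\sum_i\ee^{-u_i/r},\qquad u_i=(h_i-\kappa)_+,\qquad
\bar G_r=\E\av{G_r}.
\end{equation}

{\em Results.---}The first theorem fixes the position of the edge and its
exponent.

\begin{theorem}\label{th:main}
There are absolute constants $c_*,\epsilon_*>0$ such that, for
$e=e_0+\epsilon$ with $0<\epsilon\le\epsilon_*$ and for every $0<\delta<1$,
typically
\begin{equation}
c_*\,\epsilon^{2/3}\le\frac1N\ln\mathcal N(e,\delta)
\le(9/2)^{1/3}(\epsilon+2\delta)^{2/3}.
\label{eq:main}
\end{equation}
In particular,
$c_*(e-e_0)^{2/3}\le\Sigma_-(e)\le\Sigma_+(e)\le(9/2)^{1/3}(e-e_0)^{2/3}$.
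\end{theorem}

There are typically no configurations at any fixed energy below $e_0$. The
complexity thus vanishes exactly at $e_0$. It does so with infinite slope,
whereas the 1RSB curve ends with slope $4.013$~\cite{dCL1}. The second theorem
shows that a much stronger notion of stability leaves the exponent unchanged.

\begin{theorem}\label{th:gap}
Let $\Lambda=\ln(1/\epsilon)$. The bounds~\eqref{eq:main} remain true if one
counts only the states with all of the following properties.
\begin{itemize}
\item[(a)] All but $\delta N$ of the fields $h_i$ exceed
$\epsilon^{1/3}/(2\Lambda^{8})$.
\item[(b)] No flip of at most $N\epsilon^{2/3}/\Lambda^{18}$ spins lowers the
energy.
\item[(c)] Every sequence of single flips leading to a lower energy first
raises $\cH$ by at least $N\epsilon/\Lambda^{26}$.
\end{itemize}
\end{theorem}

The gap protects these states against heating. For $m\in[-1,1]^N$,
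$Q=|m|^2/N$ and $\beta=1/T$, the TAP equations and free energy are
\begin{equation}
m_i=\tanh\big\{\beta(Jm)_i-\beta^2(1-Q)m_i\big\},\qquad
f(m)=\frac{\cH(m)}N-\frac TN\sum_iS\Big(\frac{1+m_i}2\Big)
-\frac\beta4(1-Q)^2 .
\label{eq:tap}
\end{equation}

\begin{corollary}
If $0<\epsilon\le\epsilon_*$ and $0<T\le\epsilon^{1/3}/\Lambda^{10}$, there
are typically at least $\exp(c_*\epsilon^{2/3}N)$ TAP solutions with
$|f(m)-e_0-\epsilon|\le\epsilon^2$ that satisfy Plefka's
criterion~\cite{Plefka}, $\beta^2N^{-1}\sum_i(1-m_i^2)^2<1$.
\end{corollary}

{\em Origin of the complexity.---}We outline the argument here. The complete
proofs are in the Appendices. The upper bound follows from the bound $2T^2$ on
the equilibrium entropy (Appendix~\ref{app:parisi}).

The lower bound comes from a conflict between two facts. First, there are
configurations arbitrarily close in energy to the ground state that have a
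linear pseudogap, so that $G_r$ is of order $r^2$
(Appendix~\ref{app:fields}). Second, an ensemble of stable states with weight
$\ee^{-y\cH}$ cannot have a pseudogap below the scale $1/y$. Indeed,
Eq.~\eqref{eq:ibp} expresses the density of fields at any such scale through
the forces at the wall, and comparing two scales gives
\begin{equation}
\bar G_\ell/\ell\ \ge\ c\,\bar G_r/r,\qquad \ell\le r\le c/y .
\end{equation}
The configurations with a pseudogap must therefore be outweighed. They have
nearly the largest possible weight, so the others can outweigh them only by
their number. A small bias in favor of the pseudogap makes this quantitative,
and yields an entropy of order $y^{-2}$ at an excess energy of order $y^{-3}$
(Appendix~\ref{app:compare}).

The pressure on the wall is at most of order $1/y$, up to logarithms. We can
then move the wall to $\kappa>0$ without exhausting the entropy, and select an
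energy window (Appendix~\ref{app:wall}). Once $\kappa>0$, each nearly stable
configuration is close to an exactly stable one (Appendix~\ref{app:exact}).

{\em Discussion.---}Near $e_0$, three counts have logarithms of the same order
$N(e-e_0)^{2/3}$: all configurations, the stable states, and the states
enclosed by extensive barriers. Deep traps are thus abundant arbitrarily close
to the ground state, although the equilibrium phase is marginal.

Several questions remain open. We do not prove that $\Sigma_-=\Sigma_+$, and we
do not determine the prefactor. The constants $c_*$ and $\epsilon_*$ given by
the proof are very small. The gap and the barriers in Theorem~\ref{th:gap} are
lower bounds, which we do not show to be optimal. At $T>0$ the Corollary stops
short of the equilibrium free energy, so it does not prove the
finite-temperature part of the conjecture of Ref.~\cite{dCL1}.

\appendix

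\section{Gaussian estimates}
\label{app:gauss}

Typically $\|J\|\le3$, and $\min_se(s)$ lies within any fixed distance of
$e_0$. Note that $N^{-1}\sum_i|h_i|\le\|J\|$. Since $\|J\|$ has a Gaussian
tail, atypical samples contribute $o(1)$ to all the averages below.

At fixed $s$, the vector $(h_i)$ is a $\sqrt2$-Lipschitz function of the
standard Gaussians $\sqrt NJ_{ij}$. For the weights~\eqref{eq:W},
$N^{-1}\ln\sum_sW$ is therefore $O(N^{-1/2})$-Lipschitz. It is typically within
any fixed distance of its mean~\cite{Ledoux}, uniformly in $\kappa$.

Let $\omega(\eta)=3\sqrt{\eta\ln(6/\eta)}$ and fix $\eta_{\min}>0$. Typically,
for all $\eta_{\min}\le\eta\le\eta'\le1$ and all $x,x'\in[-1,1]^N$,
\begin{equation}
|x\cdot Jx'|\le N\sqrt{\eta\eta'}\;\omega(\eta')
\qquad\text{if }\|x\|_1\le\eta N,\quad\|x'\|_1\le\eta'N .
\label{eq:sparse}
\end{equation}
By bilinearity it suffices to check vectors in $\{0,\pm1\}^N$ with
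$n=\lceil\eta N\rceil$ and $n'=\lceil\eta'N\rceil$ nonzero entries. There are
at most $(6N/n')^{2n'}$ such pairs, and each $x\cdot Jx'$ has variance at most
$2nn'/N$. A union bound gives Eq.~\eqref{eq:sparse}, because $3^2>8$.

If the spins of $s$ are flipped independently with probabilities $t_i$, the
mean energy becomes
\begin{equation}
\cH(s)+2\sum_it_ih_i-2\sum_{ij}K_{ij}t_it_j .
\label{eq:flip}
\end{equation}
Use this product measure in the Gibbs variational principle for
$Z_\beta=\sum_s\ee^{-\beta\cH(s)}$. For $\beta=1/(2r)$ and every $s$,
\begin{equation}
\frac1N\ln Z_\beta+\beta e(s)\ge
\frac1N\sum_it_i\Big(\ln\frac1{t_i}-\frac{h_i}r\Big)
+\frac1{Nr}\sum_{ij}K_{ij}t_it_j .
\label{eq:var}
\end{equation}

\section{The Parisi solution and its entropy}
\label{app:parisi}

\subsection{Known results}

Let $\beta>1$, let $\mu$ be the Parisi measure, and put
$\alpha(t)=\mu([0,t])$. Let $\Phi$ solve
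$\partial_t\Phi+\frac{\beta^2}2(\Phi''+\alpha\Phi'^2)=0$ with
$\Phi(1,x)=\ln2\cosh x$. It is even and convex in $x$. Let
$dX_t=\beta^2\alpha\Phi'(t,X_t)dt+\beta\,d\xi_t$, where $X_0=0$ and $\xi$ is a
Brownian motion. We use the following theorems.

(I) The limit $P(\beta)=\lim_NN^{-1}\E\ln Z_\beta$ equals
$\Phi(0,0)-\frac{\beta^2}2\int_0^1t\alpha\,dt$, and
$P'(\beta)=\beta\int_0^1t\alpha\,dt$~\cite{Talagrand}.

(II) On the support of $\mu$, one has $\E\,\Phi'(t,X_t)^2=t$~\cite{AC}.

(III) The support of $\mu$ is an interval $[0,q]$ with $0<q<1$
(Ref.~\cite{Lopatto}, Theorem~1.1).

(IV) Let $q'$ belong to the support of $\mu$. If $\zeta>0$ is small enough and
$k$ large enough, then with probability tending to one there are
$s^1,\dots,s^k$ whose pairwise overlaps $s^a\cdot s^b/N$ are within $\zeta$ of
$q'$, and for which $k^{-1}\sum_ae(s^a)\le\min_se(s)+1/\beta$.

Statement (IV) follows from Theorems~1 and~2 of Chen, Panchenko and
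Subag~\cite{CPS}. They show that the sum of $\exp\{-\beta\sum_a\cH(s^a)\}$ over
tuples with these overlaps exceeds $(Z_\beta\,\ee^{-N/4})^k$. The sum has at
most $2^{kN}$ terms, and $\ln2+1/4<1$.

\subsection{Bound on the entropy}

\begin{lemma}\label{le:entropy}
For $\beta>1$, one has $1-q\le1/\beta$ and
$P(\beta)\le-\beta e_0+2/(3\beta^2)$.
\end{lemma}

\begin{proof}
The process $M_t=\Phi'(t,X_t)$ satisfies $dM=\beta\Phi''d\xi$, and
$\Phi''(t,X_t)$ has drift $-\beta^2\alpha\Phi''^2$. By (II) and (III),
$\E M_t^2=t$ and hence $\beta^2\E\Phi''^2=1$ on $[0,q]$. Also,
$\Phi(q,x)=\ln2\cosh x+\beta^2(1-q)/2$. Therefore
\begin{equation}
\E\sech^4X_q=T^2,\qquad 1-q=\E\sech^2X_q\le T,\qquad
\E\Phi''(t,X_t)=1-q+\int_t^q\alpha .
\end{equation}
With $A=\int_0^qt\alpha\,dt$, It\^o's formula gives
$\E\Phi(q,X_q)=\Phi(0,0)+\beta^2A/2$ and
$\E X_qM_q=\beta^2\{2A+q(1-q)\}$. Substituting in (I), the entropy is
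\begin{equation}
P-\beta P'=\E\,\sigma(X_q)-\frac{\beta^2}4(1-q)^2,\qquad
\sigma(x)=\ln2\cosh x-x\tanh x .
\end{equation}

By Girsanov's theorem, the law of $X$ on $[0,q]$ has density
$\exp\{\Phi(q,Y_q)-\int\Phi(t,Y_t)\mu(dt)\}$ with respect to that of
$Y=\beta\xi$. So $X_q$ has density $\rho(x)\cosh x$, where $\rho$ is even and,
by Pr\'ekopa's theorem, log-concave. This factorization is also used in
Ref.~\cite{Lopatto}. In particular, $\rho$ decreases with $|x|$.

Let $\psi=\sigma-2\sech^4$. For $x>0$,
\[
\psi'(x)=x\sech^2x\,\Big(8\sech^2x\,\frac{\tanh x}x-1\Big)
\]
changes sign once, from positive to negative. Since $\psi(0)<0$ and
$\psi(\infty)=0$, the function $\psi$ is negative up to some $x_0$ and positive
afterwards. An integration by parts gives
$\int\sigma\cosh=\int\sech=\pi=2\int\sech^3$, so $\int\psi\cosh=0$. Hence
\[
\E\psi(X_q)=\int\psi(x)\cosh x\,\{\rho(x)-\rho(x_0)\}\,dx\le0 .
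\]
The entropy is thus at most $2T^2$. It is the $T$ derivative of $TP(1/T)$,
which tends to $-e_0$ as $T\to0$. Integration gives the claim.
\end{proof}

At most $Z_\beta\,\ee^{\beta N(e+\delta)}$ configurations have
$e(s)\le e+\delta$. Lemma~\ref{le:entropy} with $T^3=3(\epsilon+\delta)/4$ and
the concentration of $\ln Z_\beta$ prove the upper bound in
Eq.~\eqref{eq:main}.

\section{Local fields close to the ground state}
\label{app:fields}

In this Appendix $\kappa=0$. The linear pseudogap is a classical
prediction~\cite{PP,SD,Pankov}. We prove the form that we need.

\begin{lemma}\label{le:fields}
Let $0<r<1/2$ and $c_1=5\times10^{-6}$.
\begin{itemize}
\item[(a)] For every $\zeta>0$ there is $\epsilon'>0$ such that typically all
$s$ with $e(s)\le e_0+\epsilon'$ have $G_r(s)\le150r^2$ and $v(s)\le\zeta$.
\item[(b)] For every $\epsilon'>0$, with probability tending to one, some $s$
has $e(s)\le e_0+\epsilon'$ and $G_r(s)\ge c_1r^2$.
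\item[(c)] There is an absolute $r_0>0$ such that, for any $r_{\min}>0$, the
following holds typically. For all $r\in[r_{\min},r_0]$, every $s$ with
$e(s)\le e_0+6r^3$ has at most $Nr^2\ln(1/r)$ fields $h_i\le r$.
\end{itemize}
\end{lemma}

\subsection{Upper bounds}

\begin{proof}[Proof of (a)]
Take $t_i=(v/6)\one\{h_i<0\}$ in Eq.~\eqref{eq:flip}. With $\|J\|\le3$ this
gives $v^2\le6\{e(s)-\min e\}$, which proves the bound on $v$.

Now let $\av{\cdot}$ be the ordinary Gibbs average at a large inverse
temperature $b$. When $J$ is Gaussian and $s$ is a Gibbs sample, the matrix $K$
has density $2^N\exp(b\sum_{i<j}K_{ij})/Z_b(K)$ with respect to the Gaussian
law. This density is log-concave, a fact also exploited in other recent work
(see, e.g., Ref.~\cite{EA}). Gaussian concentration therefore applies to
$K$~\cite{Ledoux}, and for $z>0$,
\begin{equation}
\E\av{\one\{|G_r-\bar G_r|>z\}}\le2\ee^{-Nr^2z^2/4}.
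\label{eq:conc}
\end{equation}

Put $g_i=\ee^{-u_i/r}$. Equation~\eqref{eq:ibp} with $a_{ij}=g_ig_j$ has a
nonnegative right side. Hence
\[
\frac1N\,\E\Big\langle\sum_{ij}K_{ij}g_ig_j\Big\rangle
\ge-\frac2r\,\E\av{G_r^2}=-\frac2r\,\bar G_r^2-o(1).
\]
Average Eq.~\eqref{eq:var} with $t_i=tg_i$ and $0<t\le1$. By
Lemma~\ref{le:entropy} and $\E\av{e(s)}\le e_0+(\ln2)/b+o(1)$,
\[
t\bar G_r\ln\frac1t-\frac{2t^2\bar G_r^2}{r^2}
\le\frac83r^2+\frac{\ln2}{2rb}+o(1).
\]
If $\bar G_r>r^2$, the choice $t=r^2/\bar G_r$ gives $\ln(\bar G_r/r^2)\le5$
for large $b$. In either case $\bar G_r\le149r^2$.

By Eq.~\eqref{eq:conc} and Markov's inequality, the Gibbs weight of
$\{G_r>150r^2\}$ is typically below $\ee^{-Nr^6/8}$. By
Lemma~\ref{le:entropy}, typically every single $s$ with
$e(s)\le e_0+\epsilon'$ has weight at least
$\ee^{-N(b\epsilon'+b^{-2})}$. It remains to choose $b$, and then $\epsilon'$,
so that $b\epsilon'+b^{-2}<r^6/8$.
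\end{proof}

\begin{proof}[Proof of (c)]
Suppose that $s$ violates the claim. Choose $\lceil Nr^2\ln(1/r)\rceil$ sites
with $h_i\le r$. Set $t_i=1/\ln(1/r)$ on them and $t_i=0$ elsewhere. By
Eq.~\eqref{eq:sparse}, the right side of Eq.~\eqref{eq:var} is at least
$r^2\{\ln\ln(1/r)-1-3\sqrt2\}-o(1)$. By Lemma~\ref{le:entropy}, the left side
is typically at most $6r^2$, uniformly on $[r_{\min},r_0]$. This is a
contradiction if $r_0$ is small enough.
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of (b)]
We use Subag's idea that many replicas with equal overlaps make a union bound
over their center affordable~\cite{Subag,CPS}. Let $\Delta=(r/140)^2$. Fix
$k\ge10$ with $k\Delta>\ln(k+1)$.

By (III) and Lemma~\ref{le:entropy}, $1-\Delta$ is in the support of $\mu$ for
all large $\beta$. Apply (IV) with at least $2k$ replicas, and keep the $k$ of
lowest energy. We obtain $s^1,\dots,s^k$ with energies arbitrarily close to
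$e_0$ and pairwise overlaps arbitrarily close to $1-\Delta$. By (a), we may
assume that each has $G_{\sqrt\Delta}\le150\Delta$ and $v\le\Delta^{3/2}$.

Put $m=k^{-1}\sum_as^a$, $x^a=s^a-m$ and $\pi_i=(1-|m_i|)/2$. Define
\[
U=\frac1{kN}\sum_ax^a\cdot Jx^a,\qquad
S_m=\frac1N\sum_iS(\pi_i),\qquad
V=\frac1{kN}\sum_{a,i}\pi_i\,(h_i^a)_+ .
\]
The matrix $x^a\cdot x^b/N$ is arbitrarily close to
$\Delta(\delta_{ab}-1/k)$. For a fixed tuple with these overlaps, $U$ is thus
a centered Gaussian of variance at most $2\Delta^2/(kN)$. There are at most
$(k+1)^N$ centers $m$, and at most $\ee^{kNS_m}$ tuples with a given center. By
a union bound, typically every such tuple has
\[
U\le2\Delta\sqrt{S_m+\Delta}.
\]

On the other hand, $\sum_ax^a=0$ gives
\[
U=\frac1{kN}\sum_{a,i}(1-m_is_i^a)h_i^a\ge2V-2\Delta^{3/2}.
\]
The inequality $S(\pi)\le\pi(1-\ln\pi)\le\pi z+\ee^{-z}$, with
$z=(h_i^a)_+/\sqrt\Delta$, gives $S_m\le V/\sqrt\Delta+150\Delta$. Combining
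the three bounds, $\hat V=V/\Delta^{3/2}$ satisfies
$\hat V\le1+(\hat V+151)^{1/2}$. Hence $\hat V\le14$.

Finally, $N^{-1}\sum_i\pi_i\ge(1-|m|^2/N)/4\ge\Delta/5$. Since
$\ee^{-u/r}\ge\pi(1-u/r)$ for $\pi\in[0,1]$,
\[
\frac1k\sum_aG_r(s^a)\ge\frac\Delta5-\frac{14\Delta^{3/2}}r
=\frac\Delta{10}\ge c_1r^2 .\qedhere
\]
\end{proof}

\section{Entropy of nearly stable configurations}
\label{app:compare}

\subsection{Comparison of two field scales}

\begin{lemma}\label{le:compare}
Let $0\le\kappa\le1$, $0<\ell\le r\le1/24$ and $0\le y\le1/(12r)$. Suppose
that $p_i=w_i+y/2+f_i$, and put $\mathcal F=\E\av{N^{-1}\sum_i|f_i|}$. Then,
for every $\lambda$,
\begin{equation}
\frac{\bar G_r}r\le14\,\frac{\bar G_\ell}\ell+24\,\mathcal F+o(1).
\label{eq:compare}
\end{equation}
\end{lemma}

\begin{proof}
Use Eq.~\eqref{eq:ibp} with $a^r_{ij}=\max(g_i,g_j)$, where
$g_i=\ee^{-u_i/r}$. Its average over pairs lies between $G_r$ and $2G_r$. It
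equals $1$ whenever $w_i+w_j\neq0$, so the wall contributes
\[
\mathcal W_r=\big[(w_i+w_j)\big(1-\tau_{ij}\,a^{r}_{ij}(s')\big)\big].
\]
We have $0\le a^\ell\le a^r\le1$. Checking $\tau=1$ and $\tau=-1$ separately
gives $1-\tau a^r\le2(1-\tau a^\ell)$. Therefore
\begin{equation}
\mathcal W_r\le2\mathcal W_\ell .
\label{eq:key}
\end{equation}

We now bound the other terms of Eq.~\eqref{eq:ibp}. The force $y/2$ contributes
between $0$ and $4y\bar G_r$. The forces $f_i$ contribute at most $4\mathcal F$
in absolute value. Since $-\nabla a^r=r^{-1}a^r\one\{u_i,u_j>0\}$ and
$a^\ell=1$ where this indicator vanishes,
\[
-[\nabla a^r]\ge(\bar G_r-2\bar G_\ell)/r,\qquad
-[\nabla a^\ell]\le2\bar G_\ell/\ell .
\]
For the first term, let $I_t=\{i:g_i>t\}$. Then
\[
\sum_{ij}K_{ij}a^r_{ij}=2\sum_ih_ig_i-\int_0^1dt\sum_{i,j\in I_t}K_{ij},
\qquad
\sum_ih_ig_i=\sum_iu_ig_i+N(\kappa G_r-v).
\]
If $\|J\|\le3$, the integral is at most $3NG_r$ in absolute value. Since $g_i$
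decreases with $u_i$, also $0\le\sum_iu_ig_i\le G_r\sum_iu_i\le3NG_r$. So
$N^{-1}\sum_{ij}K_{ij}a^r_{ij}+2v$ lies between $-3G_r$ and $11G_r$.

With $\bar v=\E\av v\ge0$ we have shown that, up to $o(1)$,
\begin{align*}
\mathcal W_r&\ge(1/r-3-4y)\bar G_r-2\bar G_\ell/r-2\bar v-4\mathcal F,\\
\mathcal W_\ell&\le(2/\ell+11)\bar G_\ell-2\bar v+4\mathcal F .
\end{align*}
Insert these in Eq.~\eqref{eq:key}, and use $1/r-3-4y\ge1/(2r)$ and
$2/r+4/\ell+22\le7/\ell$.
\end{proof}

\subsection{Bias towards the pseudogap}

Define
\begin{equation}
Z(\kappa)=\sum_s\exp\{-yN(e(s)-e_0)-\lambda Nv(s)\},\qquad
F(\kappa)=\frac1N\E\ln Z(\kappa).
\label{eq:Z}
\end{equation}

\begin{lemma}\label{le:F0}
There is an absolute $c_2>0$ such that $\liminf_NF(0)\ge c_2/y^2$ for all
$y\ge2$ and all $\lambda$.
\end{lemma}

\begin{proof}
Set $r=1/(12y)$, $\ell=c_1r/24000$ and $\theta=\ell/(80r)$. Multiply each term
of $Z(0)$ by $\exp\{N(\theta G_r-G_\ell)\}$, and call the sum $\tilde Z$. In
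this biased ensemble $\mathcal F\le\theta\bar G_r/r+\bar G_\ell/\ell$.
Lemma~\ref{le:compare} gives
$(1-24\theta)\bar G_r/r\le38\bar G_\ell/\ell+o(1)$. As $24\theta<1/2$, it
follows that $\theta\bar G_r-\bar G_\ell\le o(1)$. By Jensen's inequality,
\[
F(0)-\frac1N\E\ln\tilde Z
=\frac1N\E\ln\av{\ee^{-N(\theta G_r-G_\ell)}}\ge-o(1).
\]

To bound $\tilde Z$ from below, keep only the configuration supplied by
Lemma~\ref{le:fields}(b). Its excess energy is arbitrarily small. By
Lemma~\ref{le:fields}(a), so is its $v$, and it has $G_\ell\le150\ell^2$. Since
$N^{-1}\ln\tilde Z$ concentrates,
\[
\liminf_N\frac1N\E\ln\tilde Z\ge\theta c_1r^2-150\ell^2=150\ell^2 .
\]
The last quantity is an absolute constant times $y^{-2}$.
\end{proof}

\section{Opening a gap and fixing the energy}
\label{app:wall}

From now on $\epsilon$ is small, $e=e_0+\epsilon$, and
\[
y=(6/\epsilon)^{1/3},\qquad L=\ln y,\qquad
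\kappa_*=\epsilon^{1/3}/\Lambda^8\le1/(yL^8),\qquad\lambda\ge y^4 .
\]
Call $s$ {\em good} if $e(s)\le e$ and $v(s)\le1/\lambda$. By
Lemma~\ref{le:entropy}, the terms of $Z(\kappa)$ with $e(s)>e$ typically sum to
at most
\[
\ee^{-Ny\epsilon/2}\,\ee^{Nye_0/2}Z_{y/2}\le\ee^{-N/(4y^2)} .
\]
Also, for any fixed $\zeta>0$, typically $\ee^{-yN(e(s)-e_0)}\le\ee^{\zeta N}$
for all $s$. The terms with $v>1/\lambda$ then sum to at most
$2^N\ee^{-N+\zeta N}$. So the configurations that are not good typically
contribute less than $1$ to $Z(\kappa)$.

\subsection{Pressure on the wall}

\begin{lemma}\label{le:pressure}
For large $N$ and almost every $\kappa\in[0,1/y]$, if
$F(\kappa)\ge c_2/(2y^2)$ then $-F'(\kappa)\le CL^7/y$.
\end{lemma}

\begin{proof}
We work in the ensemble~\eqref{eq:Z}, where $-F'(\kappa)=[w_i]$. All estimates
are uniform in $\kappa$. Typically $Z(\kappa)\ge\ee^{Nc_2/(3y^2)}$. Let
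$d_0=(yL)^{-2}$, so that $S(d_0)\le3/(y^2L)$. Up to an exponentially small
probability, the samples $s,s'$ are therefore good, and $s'$ differs from both
$s$ and $-s$ on at least $d_0N$ sites.

By Lemma~\ref{le:fields}(c), a good configuration satisfies
\begin{equation}
N^{-1}\#\{i:u_i\le t\}\le n(t):=\min\{1,L(t+1/y)^2\}
\qquad\text{for all }t\ge0 .
\label{eq:n}
\end{equation}
For $t+1/y>r_0$ this is trivial once $L\ge r_0^{-2}$.

Let $\chi(u)=(u+1/y)^{-2}$ and $M=N^{-1}\sum_j\chi(u_j)$. Jensen's inequality
gives $M\ge(\|J\|+1)^{-2}\ge1/16$. For good configurations,
\begin{equation}
M\le\int_0^\infty|\chi'(t)|\,n(t)\,dt\le3L^2 .
\label{eq:M}
\end{equation}
We apply Eq.~\eqref{eq:ibp} to
\[
a_{ij}=\frac1M\,\big(1-y\min(u_i,u_j)\big)_+\;\chi\big(\max(u_i,u_j)\big).
\]

{\em Left side.} We have $|\chi'|\le2y\chi$, and differentiating $M$ gives
$O(1/N)$. Hence
\[
|\nabla a_{ij}|\le\frac{3y}M
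\big(\one\{u_i\le1/y\}\chi(u_j)+\one\{u_j\le1/y\}\chi(u_i)\big)+O(1/N).
\]
By Eq.~\eqref{eq:n}, $[\,|\nabla a|\,]\le24L/y+o(1)$. Next, write
\[
Ma_{ij}=\int_0^{1/y}\!y\,dt\int_0^\infty\!dt'\,|\chi'(t')|\,
\big\{\one_I(i)\one_{I'}(j)+\one_{I'}(i)\one_I(j)-\one_I(i)\one_I(j)\big\},
\]
with $I=\{i:u_i\le\min(t,t')\}$ and $I'=\{i:u_i\le t'\}$. Apply
Eq.~\eqref{eq:sparse} with $\eta=n(\min(t,t'))\le4L/y^2$ and $\eta'=n(t')$.
Each of the three products, summed against $K_{ij}$, is at most
$CN(L/y)n(t')$ in absolute value. By Eq.~\eqref{eq:M}, the left side of
Eq.~\eqref{eq:ibp} is at most $CL^3/y$.

{\em Right side.} The contribution of $-y\cH$ is nonnegative, and we drop it.
Suppose that $w_i\ne0$. Then $u_i=0$, so the average of $a_{ij}$ over $j$ is
$1+O(1/N)$. For the second sample, $0\le a'_{ij}\le\chi(u'_j)/M'$ always holds.
With $\mathcal D=\{j:\tau_{ij}=-1\}$ we get
\begin{equation}
\frac1{N-1}\sum_{j\ne i}(a_{ij}-\tau_{ij}a'_{ij})
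\ge\frac1{NM'}\sum_{j\in\mathcal D}\chi(u'_j)-O(1/N).
\label{eq:D}
\end{equation}
The configuration $s'$ is obtained from $s$ or $-s$ by flipping $\mathcal D$.
Thus $d=|\mathcal D|/N\ge d_0$, and
\[
\sum_{j\in\mathcal D}(h_j+h'_j)=2\sum_{j,k\in\mathcal D}K_{jk}.
\]
Both configurations are good, and $1/\lambda\le d_0^{3/2}$. By
Eq.~\eqref{eq:sparse}, the mean of $u'_j$ over $\mathcal D$ is at most
$2\omega(d)+2/(\lambda d)\le C\sqrt{dL}$. The convexity of $\chi$ now gives
\[
\frac1N\sum_{j\in\mathcal D}\chi(u'_j)
\ge\frac d{(C\sqrt{dL}+1/y)^2}\ge\frac c{L^2}.
\]
By Eqs.~\eqref{eq:M} and~\eqref{eq:D}, the right side of Eq.~\eqref{eq:ibp} is
at least $cL^{-4}[w_i]-o(1)$. Comparing the two sides proves the lemma.
\end{proof}

For small $\epsilon$ we have $\kappa_*CL^7/y\le c_2/(4y^2)$. Starting from
Lemma~\ref{le:F0}, the Lipschitz function $F$ therefore stays above
$c_2/(2y^2)$ on $[0,\kappa_*]$ for large $N$. We fix $\kappa=\kappa_*$ for the
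rest of the paper, and define $c_*$ by $3c_*\epsilon^{2/3}=c_2/(4y^2)$.
Keeping the good terms of $Z(\kappa_*)$, we have typically
\begin{equation}
\sum_{s:\,e(s)\le e}\ee^{-\lambda Nv(s)}\ge\exp(3c_*\epsilon^{2/3}N).
\label{eq:cumul}
\end{equation}

\subsection{No empty energy window}

\begin{lemma}\label{le:window}
For every $B>0$ and $\lambda\ge y^4$, typically at least
$\exp(2c_*\epsilon^{2/3}N)$ configurations have $|e(s)-e|\le1/B$ and
$v(s)\le1/\lambda$.
\end{lemma}

\begin{proof}
Compare a one-sided and a two-sided constraint on the energy:
\[
Z_{\rm one}=\sum_s\ee^{-NB(e(s)-e)_+-\lambda Nv(s)},\qquad
Z_{\rm two}=\sum_s\ee^{-NB|e(s)-e|-\lambda Nv(s)} .
\]
We claim that $N^{-1}\E\ln(Z_{\rm one}/Z_{\rm two})\to0$. If not, by
concentration, $Z_{\rm two}/Z_{\rm one}$ is typically exponentially small along
a subsequence. The two sums have the same terms for $e(s)>e$. In the one-sided
ensemble the event $e(s)>e$ then has probability $o(1)$.

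The constraint exerts a force only on that event, so $\mathcal F=o(1)$. Apply
Lemma~\ref{le:compare} with its parameter $y$ equal to $0$ and with $r=1/24$.
By Jensen's inequality $G_{1/24}\ge\ee^{-72}$, and so
\[
\bar G_\ell\ge\ee^{-72}\ell-o(1)\qquad(0<\ell\le1/24).
\]
Take the absolute constant $\ell=\ee^{-72}/400$. Moving the wall from $0$ to
$\kappa_*$ increases $G_\ell$ by a factor of at most $\ee^{\kappa_*/\ell}$. If
$\epsilon_*$ is small enough, this factor is at most $2$, and
Lemma~\ref{le:fields}(a) gives $\bar G_\ell\le300\ell^2+o(1)$. The two bounds
contradict each other, which proves the claim.

By Eq.~\eqref{eq:cumul} and concentration, typically
$Z_{\rm two}\ge1+\exp(2c_*\epsilon^{2/3}N)$. Each of its terms is at most $1$.
Those with $|e(s)-e|>1/B$ or $v(s)>1/\lambda$ sum to at most $2^N\ee^{-N}<1$.
\end{proof}

\section{Exact states}
\label{app:exact}

A gap in the fields prevents a few unstable spins from starting a large
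avalanche. This idea is familiar from the study of gapped
states~\cite{DGZ,MSS,HS}. Stability against several flips was considered in
Ref.~\cite{BiM}.

\subsection{Zero temperature: proof of Theorems~\ref{th:main}
and~\ref{th:gap}}

Let $\eta_1=2\kappa^2/\Lambda^2$. For small $\epsilon$ we have
$\omega(\eta_1)\le\kappa/4$. Choose $\eta_0\le\eta_1/4$ small, depending on
$\epsilon$ and $\delta$. Apply Lemma~\ref{le:window} with $B=2/\delta$ and
$\lambda\ge\max\{y^4,4/(\kappa\eta_0)\}$, and let $s$ be one of its
configurations.

Flip any $dN$ spins of $s$, with $\eta_0\le d\le\eta_1$. By
Eqs.~\eqref{eq:sparse} and~\eqref{eq:flip}, the energy rises by at least
\begin{equation}
2N\{\kappa d-1/\lambda-d\,\omega(d)\}\ge\kappa dN .
\label{eq:barrier}
\end{equation}
Let $\hat s$ minimize $\cH$ in the Hamming ball of radius $\eta_1N$ around $s$.
By Eq.~\eqref{eq:barrier}, $\hat s$ is within $\eta_0N$ of $s$. It therefore
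has the lowest energy within a distance
$\eta_1N/2=N\epsilon^{2/3}/\Lambda^{18}$ of itself. This proves (b). It also
proves stability, since almost surely no field vanishes.

A path from $\hat s$ to a lower energy must leave the ball. On the boundary of
the ball, Eq.~\eqref{eq:barrier} gives
$\cH-\cH(\hat s)\ge\kappa\lfloor\eta_1N\rfloor\ge N\epsilon/\Lambda^{26}$.
This proves (c).

Finally, $|J(\hat s-s)|^2\le36\eta_0N$ and
$|e(\hat s)-e(s)|\le6\sqrt{\eta_0}$. At most $\eta_0N$ fields of $s$ are below
$3\kappa/4$. For small $\eta_0$, these bounds give (a) and
$|e(\hat s)-e|\le\delta$. Each $\hat s$ arises from at most $\ee^{NS(\eta_0)}$
configurations $s$. Choosing $S(\eta_0)\le c_*\epsilon^{2/3}$ leaves at least
$\exp(c_*\epsilon^{2/3}N)$ distinct states. Together with the upper bound of
Appendix~\ref{app:parisi}, this proves both theorems.\hfill$\square$

\subsection{Finite temperature: proof of the Corollary}

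The hypothesis reads $\beta\kappa\ge\Lambda^2$. Put
$\eta=2\ee^{-\beta\kappa/2}$. As $\epsilon\to0$, both $\eta$ and $\beta^2\eta$
vanish faster than any power of $\epsilon$, uniformly in the allowed $T$. Apply
Lemma~\ref{le:window} with $B=2/\epsilon^2$ and
$\lambda\ge\max\{y^4,8/(\kappa\eta)\}$. For each of its configurations $s$,
consider the compact convex set
\[
\mathcal C_s=\{m\in[-1,1]^N:\ \|m-s\|_1\le2\eta N\}.
\]

On $\mathcal C_s$ we have $\beta(1-Q)\le4\beta\eta\le\kappa/8$. At most
$\eta N/4$ sites have $h_i(s)<\kappa/2$. By Eq.~\eqref{eq:sparse} and
$\omega(\eta)<\kappa/64$, at most $\eta N/4$ sites have
$|(J(m-s))_i|\ge\kappa/8$. At all other sites,
\[
s_i\{(Jm)_i-\beta(1-Q)m_i\}\ge\kappa/4 ,
\]
so the right side of the TAP equation is within $\eta$ of $s_i$. The TAP map
therefore sends $\mathcal C_s$ into itself, and Brouwer's theorem gives a
solution $m\in\mathcal C_s$.

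This solution has $\beta^2N^{-1}\sum_i(1-m_i^2)^2\le4\beta^2\eta<1$ and
\[
|f(m)-e(s)|\le6\sqrt\eta+TS(\eta)+4\beta\eta^2\le\epsilon^2/2 .
\]
A given $m$ belongs to at most $\ee^{NS(2\eta)}$ of the sets $\mathcal C_s$,
and $S(2\eta)\le c_*\epsilon^{2/3}$. The count follows.\hfill$\square$

\begin{thebibliography}{99}
\bibitem{SK} D. Sherrington and S. Kirkpatrick, Phys. Rev. Lett. {\bf 35},
1792 (1975).
\bibitem{TE} F. Tanaka and S. F. Edwards, J. Phys. F {\bf 10}, 2769 (1980).
\bibitem{BM80} A. J. Bray and M. A. Moore, J. Phys. C {\bf 13}, L469 (1980).
\bibitem{BM81} A. J. Bray and M. A. Moore, J. Phys. C {\bf 14}, 1313 (1981).
\bibitem{MLC} M. M\"uller, L. Leuzzi, and A. Crisanti, Phys. Rev. B {\bf 74},
134431 (2006).
\bibitem{dCL1} T. de Chirico and L. Leuzzi, Quenched complexity of marginal
states in the Sherrington--Kirkpatrick spin glass, arXiv:2609.04006.
\bibitem{dCL2} T. de Chirico and L. Leuzzi, Marginal all the way down to
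equilibrium: full replica symmetry breaking among excited metastable states in
the landscape of the Sherrington--Kirkpatrick spin glass, arXiv:2612.23434.
\bibitem{ABDLO} L. Addario-Berry, L. Devroye, G. Lugosi, and R. I. Oliveira,
Local optima of the Sherrington--Kirkpatrick Hamiltonian, arXiv:1712.07775.
\bibitem{MW} B. McKenna and Q. Wu, A simple approach to the complexity of mean
field Ising spin glasses, arXiv:2611.08374.
\bibitem{DGZ} Y. Dandi, D. Gamarnik, and L. Zdeborov\'a, Maximally-stable local
optima in random graphs and spin glasses: phase transitions and universality,
arXiv:2305.03591.
\bibitem{MSS} D. Minzer, A. Sah, and M. Sawhney, On perfectly friendly
bisections of random graphs, Ann. Probab. {\bf 52} (2024).
\bibitem{CHL} W.-K. Chen, M. Handschy, and G. Lerman, On the energy landscape
of the mixed even $p$-spin model, arXiv:1609.04368.
\bibitem{TAP} D. J. Thouless, P. W. Anderson, and R. G. Palmer, Philos. Mag.
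{\bf 35}, 593 (1977).
\bibitem{Lopatto} P. Lopatto, Full replica symmetry breaking in the
Sherrington--Kirkpatrick model, arXiv:2607.11756.
\bibitem{Plefka} T. Plefka, J. Phys. A {\bf 15}, 1971 (1982).
\bibitem{Ledoux} M. Ledoux, {\em The Concentration of Measure Phenomenon}
(American Mathematical Society, 2001).
\bibitem{Talagrand} M. Talagrand, Ann. Math. {\bf 163}, 221 (2006); J. Funct.
Anal. {\bf 231}, 269 (2006).
\bibitem{AC} A. Auffinger and W.-K. Chen, Probab. Theory Relat. Fields
{\bf 161}, 817 (2015); A. Jagannath and I. Tobasco, {\em ibid.} {\bf 167}, 615
(2017).
\bibitem{CPS} W.-K. Chen, D. Panchenko, and E. Subag, The generalized TAP free
energy, arXiv:1812.05066.
\bibitem{PP} R. G. Palmer and C. M. Pond, J. Phys. F {\bf 9}, 1451 (1979).
\bibitem{SD} H.-J. Sommers and W. Dupont, J. Phys. C {\bf 17}, 5785 (1984).
\bibitem{Pankov} S. Pankov, Phys. Rev. Lett. {\bf 96}, 197204 (2006).
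\bibitem{EA} The local overlap law for the Edwards--Anderson model in high
dimension, arXiv:2612.47098.
\bibitem{Subag} E. Subag, Free energy landscapes in spherical spin glasses,
arXiv:1804.10576.
\bibitem{HS} B. Huang and M. Sellke, Strong low degree hardness for stable
local optima in spin glasses, arXiv:2501.06427.
\bibitem{BiM} G. Biroli and R. Monasson, Europhys. Lett. {\bf 50}, 155 (2000).
\end{thebibliography}
\end{document}
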